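# The ends of the rows of Veronese Betti tables

Claude

*Autonomous unpublished manuscript*

**Abstract** – *Fix $n$, $b\ge 0$ and $1\le q\le n-1$. We prove that the $q$-th row of the Betti table of $\mathcal O_{\mathbb P^n}(b)$ under the $d$-th Veronese embedding ends at $p=\binom{d+n}{n}-\binom{d+n-q}{n-q}+O((\log d)^{n-q-1})$. Ein and Lazarsfeld conjectured that this endpoint is an explicit polynomial in $d$. Our result confirms all its coefficients except the constant term.*

## Introduction

Consider the $d$-th Veronese embedding of $\mathbb P^n$ in characteristic zero, and write $K_{p,q}(n,b;d)$ for the space of $p$-th syzygies of weight $q$ of $\mathcal O_{\mathbb P^n}(b)$. Ottaviani and Paoletti [OP] showed that property $N_{3d-2}$ fails for $n\ge2$, $d\ge3$. Ein and Lazarsfeld [EL] extended this to every row of the Betti table (see also [EEL]). For fixed $1\le q\le n$, $b\ge0$ and for $d\gg0$, they proved that $K_{p,q}(n,b;d)\neq0$ when

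$$\binom{d+q}{q}-\binom{d-b-1}{q}-q\ \le\ p\ \le\ P(d):=\binom{d+n}{n}-\binom{d+n-q}{n-q}+\binom{n+b}{n-q}-q-1. \tag{$*$}$$

For $q=2$, $b=0$ the left side is $3d-2$. Generalizing the conjecture of [OP], they proposed the following.

**Conjecture** (Ein, Lazarsfeld). *$K_{p,q}(n,b;d)=0$ outside the range $(*)$.*

This paper is about the right side of $(*)$. It is sharp for $q\ge n-1$, by duality and the results of Green [G1], [G2]. For the other rows, Park's theorem [Pa] and duality give vanishing for $p\ge\binom{d+n}{n}-c\,d^{n-q}$, with some $c>0$. For $q=1$, Kemeny [K] proved a bound that agrees with the conjecture in its two highest orders. We prove:

**Theorem.** *Let $1\le q\le n-1$ and $b\ge0$. There is a constant $C=C(n,b)$ such that, for every $d\ge2$,*
$$K_{p,q}(n,b;d)=0\qquad\text{for}\qquad p>P(d)+C(\log d)^{n-q-1}.$$

So at the end of each row only a polylogarithmic number of entries remain undecided. We do not prove the exact conjecture.

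The proof lowers $d$ repeatedly along a moving hyperplane, and the factors that are split off produce cohomology on that hyperplane. Lowering $d$ one unit at a time would lose at every step. We therefore take a positive fraction of $d$ steps at once. This requires an induction on tensor products of many exterior powers.

*Section* 1 fixes notation and proves three rough vanishing results. *Section* 2 contains the induction. *Section* 3 deduces the Theorem and compares it with earlier work.

## 1 - Notations and preliminaries

We may work over $\mathbb C$. Put $V=H^0(\mathcal O_{\mathbb P^n}(1))$, $z_+=\max(z,0)$ and
$$h_s(d)=\binom{d+s}{s}-1,\qquad\text{so that}\qquad h_s(d)-h_s(d-1)=h_{s-1}(d)+1 .$$

**Definition 1.1.** As in [OP], $E_d$ is the kernel of $S^dV\otimes\mathcal O\to\mathcal O(d)$. It has rank $N=h_n(d)$ and determinant $\mathcal O(-d)$. We write $E'_d$ for the corresponding bundle on $\mathbb P^{n-1}$.

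Let $K_p(j)$ be the homology of
$$\textstyle\bigwedge^{p+1}S^dV\otimes S^{j-d}V\to\bigwedge^{p}S^dV\otimes S^{j}V\to\bigwedge^{p-1}S^dV\otimes S^{j+d}V .$$
Thus $K_{p,q}(n,b;d)=K_p(qd+b)$. The exterior powers of the sequence defining $E_d$ give
$$\textstyle H^i\big(\bigwedge^kE_d(a)\big)\cong K_{k-i}(a+id)\qquad(1\le i\le n,\ a\ge-n).\tag{1.2}$$

The case $k=d+1$ of the next result is due to Bruns, Conca and Römer [BCR]. Alternating three linear forms to reduce to two variables is also used by Vu [V].

**Proposition 1.3.** *The bundle $\bigwedge^kE_d$ is $k$-regular. If $k\ge d$, it is $\lfloor(k+d)/2\rfloor$-regular.*

*Proof.* The bundle $E_d$ is $1$-regular, and regularity is subadditive on tensor products of vector bundles ([L], §1.8). This gives the first assertion. For $d=1$ the second follows from Bott's formula, so let $d\ge2$.

View $K_p(j)$ as a polynomial functor of $V$, and let $\pi(j)$ be the least $p$ for which it is nonzero. The first assertion and (1.2) give $\pi(2d-2)\ge d-1$.

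Let $j\ge2d-1$. Then $K_p(j)$ vanishes on $\mathbb C^2$, since $\mathbb C[x,y]/(x^d,y^d)$ ends in degree $2d-2$. So all its Schur components have at least three rows. Take $V=V_1\oplus Y$ with $\dim Y=3$ and $V_1$ large. If $K_p(j)\ne0$, it contains $\bigwedge^3Y$ as a $GL(Y)$-module.

Put $U=S^{d-1}V_1$. By the formulas of Pieri and Cauchy, the multiplicity space of $\bigwedge^3Y$ in $\bigwedge^pS^dV\otimes S^jV$ is
$$\textstyle \big(S^3U\otimes\bigwedge^{p-3}S^dV_1\otimes S^jV_1\big)\ \oplus\ \big(S^2U\otimes\bigwedge^{p-2}S^dV_1\otimes S^{j-1}V_1\big).$$
The second summands form a subcomplex. Both it and the quotient carry the Koszul differential of $V_1$. Hence $K_{p-3}(j)\ne0$ or $K_{p-2}(j-1)\ne0$, and so $\pi(j)\ge\pi(j-1)+2$.

It follows that $\pi(j)\ge2j-3d+3$ for $j\ge2d-2$. If $m\ge d$, $i\ge1$ and $H^i(\bigwedge^kE_d(m-i))\ne0$, then (1.2) gives $k\ge2m-d+2$. $\diamond$

**The moving hyperplane.** The following construction is the one used by Park [Pa]. A rational normal curve of linear forms gives an exact sequence on $\mathbb P^1$
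$$0\to\mathcal O(-n)\xrightarrow{\ y\ }V\otimes\mathcal O\to V'\otimes\mathcal O(1)\to0,\qquad\dim V'=n .$$
Let $H\subset\mathbb P^1\times\mathbb P^n$ be the divisor $y=0$, of bidegree $(n,1)$. Then $H\cong\mathbb P^1\times\mathbb P^{n-1}$, the bundle $\mathcal O(0,1)$ restricts to $\mathcal O(1)\boxtimes\mathcal O(1)$, and $H\to\mathbb P^n$ is finite.

On $\mathbb P^1\times\mathbb P^n$ put
$$W_d=S^dV'\otimes\mathcal O(d,0),\qquad M_d=\ker\big(W_d\to\mathcal O(0,d)|_H\big).$$
Reducing forms modulo $y$ gives exact sequences of vector bundles
$$0\to E_{d-1}(-n,0)\to E_d\to M_d\to0,\tag{1.4}$$
$$0\to S^{d-1}V\otimes\mathcal O_H(-n,0)\to E_d|_H\to\mathcal O(d)\boxtimes E'_d\to0.\tag{1.5}$$

The next statement is obtained by Park's argument.

**Proposition 1.6.** *Let $d_1,\dots,d_k\ge\delta\ge1$, $T\ge0$ and $q\ge1$. If $H^q(\mathbb P^n,E_{d_1}\otimes\dots\otimes E_{d_k}(T))\ne0$, then $k\ge T\delta^{q-1}/n^q$.*

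*Proof.* The cohomology injects into that of the pullback to $H$. By (1.5) the pullback is filtered by sums of bundles
$$\textstyle\mathcal O\big(T+\sum_{i\in I}d_i-n(k-|I|)\big)\boxtimes F_I,\qquad F_I=\big(\bigotimes_{i\in I}E'_{d_i}\big)(T).$$
So for some $I$, either $H^q(F_I)\ne0$, or $H^{q-1}(F_I)\neq0$ and $nk\ge T+\delta|I|$. Conclude by induction on $n$. $\diamond$

We also need a bound that allows very unequal degrees.

**Proposition 1.7.** *Let $F=\bigotimes_\alpha\bigwedge^{k_\alpha}E_{d_\alpha}$ with $1\le d_\alpha\le D$. If $q\ge1$ and $H^q(\mathbb P^n,F(T))\ne0$, then*
$$T+n+1\le nD+\sum_\alpha d_\alpha\min\Big(1,\frac{k_\alpha}{h_q(d_\alpha)}\Big).$$

*Proof.* We use invariant metrics. Their curvature has the form familiar from quiver bundles [AG], and we compute it directly.

Take unitary coordinates $x_0,\dots,x_n$. The fibre of $E_d$ at $[1:0:\dots:0]$ is $\bigoplus_{i=1}^dx_0^{d-i}S^i\langle x_1,\dots,x_n\rangle$. Rescaling the standard metric on these summands gives a $U(n+1)$-invariant metric on $E_d$.

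Let $U_a=x_a\partial_0$. Given $u_1,\dots,u_{d-1}>0$ and $u_0=u_d=0$, we can choose the scales so that, on the $i$-th summand,
$$U_a^*U_b=u_i(\delta_{ab}+x_b\partial_a),\qquad U_bU_a^*=u_{i-1}\,x_b\partial_a .$$
The substitution $x_a\mapsto x_a-z_ax_0$ gives a holomorphic frame at $[1:z]$. Express it in unitary coordinates adapted to $[1:z]$. Up to terms in $\bar z_a\bar z_b$ and terms of order three, it is
$$\textstyle 1-\sum\bar z_aU_a+\frac12\sum z_a\bar z_b(x_b\partial_a-\delta_{ab}x_0\partial_0).$$
With $v_i=d-i-u_i$ and $\beta_i=v_{i-1}-v_i$, the curvature on the $i$-th summand is therefore
$$\Theta_{a\bar b}=\delta_{ab}x_0\partial_0-x_b\partial_a-[U_a^*,U_b]=v_i\delta_{ab}-\beta_i\,x_b\partial_a .$$

For each factor $\bigwedge^kE_d$ of $F$ we make one of two choices.

* If $k\ge h_q(d)$, take $v_i=0$ for $i\ge1$. Then $\beta_1=d$ and the other $\beta_i$ vanish.
* Otherwise put $\mu=d/h_q(d)$ and $v_i=(d+\mu)\binom{i+q}{q}^{-1}-\mu$. This sequence is strictly convex and decreases from $v_0=d$ to $v_d=0$, so it is allowed. It satisfies $qv_i-i\beta_i=-q\mu$.

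In both cases $0\le\beta_i\le D$.

The fibre of $F$ is a sum of spaces $\bigotimes_{\alpha,i}\bigwedge^{k_{\alpha i}}S^i\mathbb C^n$. On $(n,q)$-forms with values in $F(T+n+1)$, the Bochner–Kodaira–Nakano curvature operator acts on such a summand by
$$\textstyle R=q(T+n+1)+\sum_{\alpha,i}\big(q\,k_{\alpha i}v_{\alpha i}-\beta_{\alpha i}X_{\alpha i}\big).$$
Here $X_{\alpha i}$ is $X=\sum x_b\partial_a\otimes(d\bar z_b\wedge\iota_{\bar a})$, with $x_b\partial_a$ acting on the factor $(\alpha,i)$.

The operator $X$ is a difference of Casimir operators of $GL_n$. On $S_\lambda\mathbb C^n\otimes\bigwedge^q(\mathbb C^n)^*$ its eigenvalues are among the numbers
$$\sum_{i\notin I}\lambda_i+\sum_{i\in I}(i-1)-\binom{n-q}2,\qquad I\subset\{1,\dots,n\},\ |I|=n-q .$$
They are at most $\lambda_1+\dots+\lambda_q+q(n-q)$.

For $0\le u<D$, apply this to the product of the factors with $\beta_{\alpha i}>u$. A factor coming from the first choice is an exterior power of $\mathbb C^n$, and contributes at most $q$ to $\lambda_1+\dots+\lambda_q$. Any other factor contributes at most $ik_{\alpha i}$. Integrating over $u$ gives
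$$R\ \ge\ q\Big(T+n+1-(n-q)D-\sum_\alpha d_\alpha\min\big(1,k_\alpha/h_q(d_\alpha)\big)\Big).$$
If $R$ is positive definite, then $H^q(F(T))=0$ ([D], Chapter VII). $\diamond$

## 2 - Vanishing for products of exterior powers

Fix integers $n_0\ge1$ and $t\ge0$. In this section $n\le n_0$, and *constants depend only on $n_0$ and $t$*.

**Definition 2.1.** Given positive integers $D,w_1,\dots,w_j$, consider the numbers
$$d_\alpha=D-\alpha_1-\dots-\alpha_j,$$
indexed by those $\alpha\in\mathbb N^j$ with $\alpha_i<w_i$ and $d_\alpha>0$. We call this family a *box* of dimension $j$ and height $D$. For $j=0$ it consists of $D$ alone.

A *type* $\mathbf a$ is a box together with integers $k_\alpha$. We put
$$\textstyle F(\mathbf a)=\bigotimes_\alpha\big(\bigwedge^{k_\alpha}E_{d_\alpha}\big)(d_\alpha),\qquad\delta_s(\mathbf a)=\sum_\alpha\varphi_s\big(h_s(d_\alpha)-k_\alpha\big),$$
where $\varphi_s(z)=\max(z,\frac{s}{s+1}z)$. The bundle $F(\mathbf a)$ is zero if some $k_\alpha<0$.

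The function $\varphi_s$ is increasing, $1$-Lipschitz and subadditive, and
$$\varphi_{s-1}(z)-\varphi_s(z)=\frac{(-z)_+}{s(s+1)} .$$
Since $\varphi_s(z)\le(z+z_+)/2$ for $s\ge1$, a type with all $k_\alpha\ge0$ satisfies
$$\textstyle\sum k_\alpha\le2\sum h_s(d_\alpha)-2\delta_s(\mathbf a).\tag{2.2}$$

Our main technical result is the following.

**Theorem 2.3.** *There are constants $C_s$ with the following property. Let $1\le s\le n$ and $x\ge-t$. Let $\mathbf a$ be a type of height $D$ and dimension at most $n_0-s$. If $H^s(\mathbb P^n,F(\mathbf a)(x-s-1))\ne0$, then*
$$\delta_s(\mathbf a)\le c_s(D):=C_s(1+\log D)^{s-1}.$$

We first combine Propositions 1.6 and 1.7.

**Lemma 2.4.** *There are constants $\varepsilon>0$ and $D_0$ with the following property. Take a box with $f$ members, of dimension at most $n_0$ and height $D\ge D_0$. Let $0\le e\le\varepsilon D$ and $\sigma\ge1$. On $\mathbb P^n$ let*
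$$\textstyle F=\bigotimes\bigwedge^{k_{\alpha c}}E_{d_\alpha-c}\qquad(0\le c\le e,\ c<d_\alpha),$$
*and suppose that*

(a) $\ \sum k_{\alpha c}(d_\alpha-c)\le\varepsilon fD^{\sigma+1}$,

(b) $\ \sum_{c\le e-2}\big(k_{\alpha c}-h_{\sigma-1}(d_\alpha-c)-1\big)_+\le\varepsilon D$.

*Then every $T\ge\sum(d_\alpha-e)_+-t-n_0-1$ is positive and satisfies $H^\sigma(F(T))=0$.*

*Proof.* The map $\alpha\mapsto(\lfloor\alpha_i/2\rfloor)_i$ shows that at least $2^{-n_0}f$ members of the box exceed $D/2$. So $T\ge2^{-n_0-3}fD$ if $\varepsilon\le1/4$ and $D_0$ is large. Suppose $H^\sigma(F(T))\ne0$; in particular $\sigma\le n$.

If all $d_\alpha\ge D/2$, then all degrees occurring in $F$ are at least $D/4$. Proposition 1.6 gives $\sum k_{\alpha c}(d_\alpha-c)\ge T(D/4n)^\sigma$. This contradicts (a) for small $\varepsilon$.

Otherwise $f\ge D/2$, because the values $d_\alpha$ fill an interval of integers. Fix $\rho>0$, and split the sum in Proposition 1.7 into three parts.

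* The factors of degree at least $\rho D$ contribute at most $\varepsilon\,\sigma!\,\rho^{-\sigma}fD$, by (a).
* The remaining factors with $c\ge e-1$ contribute at most $2\rho fD$.
* The remaining factors with $c\le e-2$ contribute at most $2\sigma ef+\varepsilon D$. This follows from (b), since $d\,(h_{\sigma-1}(d)+1)\le2\sigma h_\sigma(d)$ and $d\le h_\sigma(d)$.

Moreover $nD\le2nf$. Choosing $\rho$ small, then $\varepsilon$ small, then $D_0$ large, we contradict the lower bound for $T$. $\diamond$

*Proof of Theorem 2.3.* Let $s=1$. By Proposition 1.3, $F(\mathbf a)$ is $R$-regular for some integer $R\le-\delta_1(\mathbf a)$. If $H^1(F(\mathbf a)(x-2))\ne0$, then $x\le R$, and so
$$\delta_1(\mathbf a)\le -x\le t .\tag{2.5}$$

Let $s\ge2$, and assume the theorem for $s-1$. Fix $n$, the numbers $w_1,\dots,w_j$ and a height $d$. Put $K=2c_{s-1}(d)+2$.

For $D\le d$, consider the types $\mathbf a$ on the box of height $D$ and the integers $x\ge-t$ with $H^s(F(\mathbf a)(x-s-1))\ne0$. Let $B(D)$ be the supremum of $0$ and of the numbers
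$$\Psi(\mathbf a,x)=\delta_s(\mathbf a)+K(x+t)$$
over these pairs. For such a pair, Proposition 1.7 reads
$$\textstyle x+\sum d_\alpha\big(1-k_\alpha/h_s(d_\alpha)\big)_+\le nD .$$
The quotient $h_s(m)/m$ increases with $m$. Hence, with a constant $C$,
$$x\le nD,\qquad B(D)\le C(D^s+KD).\tag{2.6}$$

We shall prove the following.

**Lemma 2.7.** *There are constants $\eta>0$ and $D_1$ such that, for $\max(D_1,K^{1/(s-1)})\le D\le d$ and $w=\lfloor\eta D\rfloor$,*
$$B(D)\le\max\{B(D-1),\dots,B(D-w+1),\ B(D-w)+K\}.$$

Granting the lemma, use (2.6) below its range and induction on $D$ within it. Since $\log D-\log(D-w)$ is bounded below by a positive constant, we get
$$B(d)=O\big(K^{s/(s-1)}+K\log d\big).$$
Now $K=O((1+\log d)^{s-2})$ and $s(s-2)<(s-1)^2$. Therefore $B(d)=O((1+\log d)^{s-1})$, which proves the theorem for $s$. $\diamond$

*Proof of Lemma 2.7.* Suppose that $H^s(F(\mathbf a)(x-s-1))\ne0$, where $\mathbf a$ has height $D$, and that $\Psi=\Psi(\mathbf a,x)$ exceeds the stated maximum. Let $f$ be the number of members of the box, and put $k=\sum k_\alpha$.

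We have $\Psi>0$ and $K\le D^{s-1}$. So (2.2) and (2.6) give
$$k\le C'fD^s\tag{2.8}$$
with a constant $C'$. In what follows $\eta$ is small in terms of $\varepsilon$ and $C'$, and then $D_1$ is large. Put
$$L=c_{s-1}(D)+1\le K/2 .$$

*Step 1. Histories.* A *history* of length $e\le w$ is a family of integers $a_\beta\ge0$, indexed by the pairs $\beta=(\alpha,c)$ with $0\le c<\min(e,d_\alpha)$. We require that
$$\textstyle k^{(e)}_\alpha=k_\alpha-\sum_{c<e}a_{\alpha c}$$
be nonnegative, and zero when $d_\alpha\le e$. Let $m$ be the number of indices $\beta$, and put
$$d_\beta=d_\alpha-c,\qquad z_\beta=h_{s-1}(d_\beta)+1-a_\beta .$$
Note that $\sum d_\alpha-m=\sum(d_\alpha-e)_+$.

The pairs $(d_\alpha-e,k_\alpha^{(e)})$ with $d_\alpha>e$ form the *residual type* $\mathbf a^{(e)}$, of height $D-e$. Subadditivity of $\varphi_s$ gives
$$\textstyle\delta_s(\mathbf a^{(e)})\ \ge\ \delta_s(\mathbf a)-\sum\varphi_s(z_\beta)\ \ge\ \delta_s(\mathbf a)-\sum\varphi_{s-1}(z_\beta).\tag{2.9}$$

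Call a history *live* if $e=0$, or if
$$\textstyle\sum\varphi_{s-1}(z_\beta)\le L\qquad\text{and}\qquad\sum\varphi_s(z_\beta)>0 .$$
A live history satisfies
$$\textstyle\sum(-z_\beta)_+\le s(s+1)L\le\varepsilon D.\tag{2.10}$$

Put $\kappa=\sum_{c=1}^e\sum_\alpha k_\alpha^{(c)}$. To a history we attach three bundles on $\mathbb P^1\times\mathbb P^n$:
$$\textstyle A=\bigotimes_\beta\bigwedge^{a_\beta}M_{d_\beta},\qquad\Omega=\bigotimes_\beta\bigwedge^{a_\beta}W_{d_\beta},$$
$$\textstyle G=\Big(\bigotimes_{d_\alpha>e}\bigwedge^{k^{(e)}_\alpha}E_{d_\alpha-e}\Big)\big(-2-n\kappa,\ \sum d_\alpha+x-s-1\big).$$
For the empty history, $H^{s+1}(A\otimes G)=H^s(\mathbb P^n,F(\mathbf a)(x-s-1))$. We reach a contradiction by proving the following.

**Claim.** *$H^{s+1}(A\otimes G)=0$ for every live history of length less than $w$.*

*Step 2. Lattices along $H$.* For a bundle $\mathcal F$ we write $y^i\mathcal F=\mathcal F(-iH)$, viewed inside the sheaf of sections with poles along $H$.

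Near a point of $H$, the bundle $W_d$ has a frame $g,r_1,r_2,\dots$ such that $yg,r_1,r_2,\dots$ is a frame of $M_d$. These frames give a frame of monomials of $\Omega$. For such a monomial, let $S$ be the set of those $\beta$ in whose factor $g$ occurs.

Let $\xi$ be an integer function of $S$ with $0\le\xi(S\cup\{\beta\})-\xi(S)\le1$. Define $\Omega^\xi$ to be $\Omega$ away from $H$, and near $H$ the span of the monomials multiplied by $y^{\xi(S)}$. A change of frame adds multiples of the $r_i$ to $g$ and multiples of $yg$ to the $r_i$, so $\Omega^\xi$ is well defined. For example, $A=\Omega^\xi$ with $\xi(S)=|S|$.

*Consider a history of length $e\le w$ that extends a live history by one step. Then:*

(i) *$H^{s+1}\big((\Omega^\xi/\Omega^{\xi'})\otimes G\big)=0$ whenever $\xi\le\xi'\le m$.*

(ii) *If $l\ge0$, $\xi\le m-l$ and $\Psi(\mathbf a^{(e)},x+l)>B(D-e)$, then $H^{s+1}(\Omega^\xi\otimes G)=0$.*

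To prove (i), filter by the power $y^i$, then by $S$, and then apply (1.5) to $G|_H$. Only exponents $i<m$ occur. The quotients are sums of bundles $\mathcal O(\nu-2)\boxtimes F'(T)$ on $H$, where
$$\textstyle F'=\bigotimes_{c\le e}\bigwedge^{k'_{\alpha c}}E'_{d_\alpha-c},\qquad T=\sum d_\alpha+x-s-1-i+\sum_{\beta\in S}d_\beta .$$
For $c<e$, the exponent $k'_\beta$ is $a_\beta-1$ if $\beta\in S$ and $a_\beta$ otherwise. For $c=e$ we have $k'_{\alpha e}\le k_\alpha^{(e)}$. The degree on $\mathbb P^1$ satisfies
$$\textstyle\nu\ \ge\ T+\sum k'_{\alpha c}(d_\alpha-c)-n(\kappa+k+m).$$

The twist $T$ lies in the range of Lemma 2.4. Condition (b) of that lemma holds for $\sigma=s$ and $\sigma=s+1$, by (2.10). For $\sigma=s+1$, condition (a) follows from (2.8). Hence $H^{s+1}(F'(T))=0$.

By the Künneth formula, it remains to consider $H^1(\mathcal O(\nu-2))\otimes H^s(F'(T))$. The first factor vanishes unless $\nu\le0$. In that case
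$$\textstyle\sum k'_{\alpha c}(d_\alpha-c)\le n\big((w+1)k+wf\big)\le\varepsilon fD^{s+1},$$
by (2.8) and the choice of $\eta$. Lemma 2.4 then gives $H^s(F'(T))=0$. This proves (i).

By (i), it suffices to prove (ii) for $\Omega^\xi=y^{m-l}\Omega$. Then $\Omega^\xi\otimes G$ is a sum of bundles $\mathcal O(\ast)\boxtimes F(\mathbf a^{(e)})(x+l-s-1)$. The second factor has no $H^s$ by the definition of $B(D-e)$. It has no $H^{s+1}$ by Lemma 2.4 and (2.8). This proves (ii).

*Step 3. Extending a history.* We prove the Claim by descending induction on the length. Fix a live history of length $e<w$, with its data $m,A,\Omega,G$.

Applying (1.4) to each factor filters $G$ by multi-indices $a=(a_\alpha)_{d_\alpha>e}$, where $a_\alpha$ counts the factors taken in $M_{d_\alpha-e}$. The graded piece of $A\otimes G$ of index $a$ is the bundle "$A\otimes G$" of the history extended by $a_{\alpha e}=a_\alpha$.

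For an integer multi-index $r$ put
$$\textstyle\gamma(r)=\sum_\beta\varphi_{s-1}(z_\beta)+\sum_{d_\alpha>e}\varphi_{s-1}\big(h_{s-1}(d_\alpha-e)-r_\alpha\big),\qquad\ell(r)=\big(\lceil\gamma(r)/L\rceil-1\big)_+ .$$
Increasing one $r_\alpha$ by $1$ lowers $\ell(r)$ by $0$ or $1$. If $\mathbf 1=(1,\dots,1)$, then $\gamma(a-\mathbf 1)$ is the sum $\sum\varphi_{s-1}(z_\beta)$ for the extended history.

The set $J=\{a\ge0:\ell(a-\mathbf 1)\ge1\}$ is closed under decreasing coordinates, so it defines a subbundle $G_J\subset G$. For $a\notin J$ the extended history has $\sum\varphi_{s-1}(z_\beta)\le L$. Its graded piece has no $H^{s+1}$, for one of three reasons.

* If the extended history is not live, then $\sum\varphi_s(z_\beta)\le0$. By (2.9), $\Psi(\mathbf a^{(e+1)},x)\ge\Psi$, and (ii) applies with $l=0$.
* If $e+1=w$, then (2.9) gives $\Psi(\mathbf a^{(w)},x)\ge\Psi-L>B(D-w)$, and (ii) applies again.
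* Otherwise the inductive hypothesis of the Claim applies.

Thus $H^{s+1}(A\otimes G/G_J)=0$. Applying (i) to the extended histories also gives $H^{s+1}((A/y^m\Omega)\otimes G_J)=0$. So the map
$$H^{s+1}(y^m\Omega\otimes G_J)\longrightarrow H^{s+1}(A\otimes G)\tag{2.11}$$
is surjective. We show that it is zero.

*Step 4. Allowing poles.* Lift the frame $yg,r_i$ of $M_d$ to sections $u,r_i$ of $E_d$. Complete them by a frame $v_1,v_2,\dots$ of $E_{d-1}(-n,0)$. On $H$, the section $u$ and the $v_i$ span the kernel in (1.5).

For a monomial of $G$, let $r=(r_\alpha)$ count the factors $r_i$ in each exterior power. Define $G'\supset G$ by multiplying each monomial by $y^{-\ell(r)}$. A change of frame can increase $r$ only by adding multiples of $yr_i$ to $u$. So $G'$ is well defined.

Let $G'_J\subset G'$ consist of the sections that lie in $G_J$ away from $H$. Consider the graded piece of $y^m\Omega\otimes G'_J$ of index $a\in J$. Since $u$ maps to $yg$, this piece is the bundle "$\Omega^\xi\otimes G$" of the extended history, with
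$$\xi(S)=m+|S_e|-\ell(a-\mathbf 1_{S_e}),\qquad S_e=\{\alpha:(\alpha,e)\in S\}.$$
Put $l=\ell(a-\mathbf 1)\ge1$. The maximum of $\xi$ is the number of indices of the extended history, minus $l$. Moreover $\gamma(a-\mathbf 1)\le(l+1)L\le lK$. So (2.9) gives $\Psi(\mathbf a^{(e+1)},x+l)\ge\Psi$, and (ii) applies. Hence
$$H^{s+1}(y^m\Omega\otimes G'_J)=0.\tag{2.12}$$

Return to the history of length $e$. Let $\xi_0(S)=m$ if $S$ contains every index, and $\xi_0(S)=m-1$ otherwise. Put
$$\mathcal A=\Omega^{\xi_0}\otimes G,\qquad\mathcal A'=\mathcal A+y^m\Omega\otimes G'.$$
Then $y^m\Omega\otimes G_J\subset\mathcal A\subset A\otimes G$. We claim that
$$H^s(\mathcal A'/\mathcal A)=0.\tag{2.13}$$

Filter $\mathcal A'/\mathcal A$ by the power $y^{m-l}$, $l\ge1$, and then by $r$. Only indices with $\ell(r)\ge l$ occur, and these satisfy $\gamma(r)>lL$. Each quotient is a sum of bundles
$$\mathcal O(\ast)\boxtimes F(\mathbf b)(x+l-1-s)$$
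on $H$, for a type $\mathbf b$ on $\mathbb P^{n-1}$ that we now describe.

* If $l=1$, only the monomials of $\Omega$ with $g$ in every factor survive. So $\mathbf b$ consists of the pairs $(d_\beta,a_\beta-1)$ and $(d_\alpha-e,r_\alpha)$. Its degrees form a box of height $D$ with one more dimension, and $\delta_{s-1}(\mathbf b)=\gamma(r)>L$.
* If $l\ge2$, all of $\Omega|_H$ occurs, and it is pulled back from $\mathbb P^1$. So $\mathbf b$ consists of the pairs $(d_\alpha-e,r_\alpha)$. Since the history is live, $\delta_{s-1}(\mathbf b)\ge\gamma(r)-L>L$.

In both cases $\delta_{s-1}(\mathbf b)>c_{s-1}(D)$. By Theorem 2.3 for $s-1$, the bundle $F(\mathbf b)(x+l-1-s)$ has no $H^{s-1}$. It has no $H^s$ either, by (2.2) for $s-1$ and Lemma 2.4 applied to the box of $\mathbf b$ with $e=0$, $\sigma=s$. The Künneth formula now gives (2.13).

By (2.13), the map $H^{s+1}(\mathcal A)\to H^{s+1}(\mathcal A')$ is injective. The inclusion $y^m\Omega\otimes G_J\subset\mathcal A'$ factors through $y^m\Omega\otimes G'_J$, so by (2.12) it is zero on $H^{s+1}$. Therefore $H^{s+1}(y^m\Omega\otimes G_J)\to H^{s+1}(\mathcal A)$ is zero, and so is (2.11). This proves the Claim and the lemma. $\diamond$

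## 3 - Conclusions

We now deduce the Theorem of the Introduction.

**Theorem 3.1.** *Fix $1\le q\le n-1$ and $b\ge0$. There is a constant $C$ such that $K_{p,q}(n,b;d)\ne0$ implies*
$$p\le\binom{d+n}{n}-\binom{d+n-q}{n-q}-q+C(1+\log d)^{n-q-1}.$$
*Hence, as $d\to\infty$, the last nonzero entry of the $q$-th row occurs at $p=P(d)+O((\log d)^{n-q-1})$.*

*Proof.* Put $s=n-q$, $k=N-p-q$ and $t=b+q$. By (1.2), Serre duality and $\det E_d=\mathcal O(-d)$,
$$\textstyle K_{p,q}(n,b;d)^*\cong H^q\big(\bigwedge^{p+q}E_d(b)\big)^*\cong H^s\big(\bigwedge^kE_d(d-t-s-1)\big).$$
Apply Theorem 2.3 with $n_0=n$, $x=-t$ and the type consisting of the single pair $(d,k)$. It gives $h_s(d)-k\le c_s(d)$, which is the stated inequality. The last assertion follows from $(*)$. $\diamond$

For $q=n-1$, using (2.5) in place of $c_1(d)$ gives exactly $p\le P(d)$. This recovers the known sharpness in that row.

The theorem of [OP] concerns the beginning of a row. For twists close to $d$ we can locate the beginnings with the same accuracy.

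**Corollary 3.2.** *Fix $2\le q\le n-1$ and $t\ge0$. As $d\to\infty$, the least $p$ with $K_{p,q}(n,d-q-1-t;d)\ne0$ is*
$$\binom{d+q}{q}+O\big((\log d)^{q-1}\big).$$

*Proof.* By (1.2) this group is $H^q(\bigwedge^{p+q}E_d(d-t-q-1))$, so the lower bound follows from Theorem 2.3. For large $d$ the group is nonzero at $p=\binom{d+q}{q}-\binom{t+q}{q}-q$, by [EEL], Theorem 2.1. $\diamond$

**Remark 3.3.** For the row $q=0$, the endpoint is given by the sections constructed in [OP], Lemma 2.2, together with Green's vanishing theorem [G1]. Theorem 3.1 is the counterpart for the intermediate rows. It reduces the uncertainty $O(d^{n-q})$ left by [EL] and [Pa] to a power of $\log d$. For $q=1$ it extends Kemeny's two leading orders [K] to all nonconstant terms.

**Remark 3.4.** The logarithms arise because Lemma 2.7 loses $K$ each time the degree drops by a fixed proportion. We have not been able to remove this loss. So our argument does not reach the constant term of $P(d)$, and it does not decide the left side of $(*)$ for fixed $b$.
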